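\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sE}{{\mathcal E}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{$\A^1$-connectedness of conic bundles with elliptic discriminant}
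\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A standard conic bundle over a rational surface whose discriminant is a smooth elliptic curve has $H^3=0$. Sarkisov showed that many of these threefolds are nevertheless irrational. We prove that, in two natural series of families, the very general member is not $\A^1$-connected, and hence is neither retract rational nor stably rational. When the base is a Halphen surface of odd index, we also show that the integral Chow motive is a sum of Tate motives. In particular, there is a unirational threefold over $\overline{\Q}$ which has the integral motive of a rational threefold and is not $\A^1$-connected.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The work of Asok and Morel \cite{AM} places $\A^1$-homotopy theory among the tools for studying rationality. They showed that a smooth projective variety $X$ is $\A^1$-connected exactly when it has a single $R$-equivalence class over every extension of the base field. Over $\C$, one has the implications
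\[
\text{stably rational}\ \Rightarrow\ \text{retract rational}\ \Rightarrow\ \A^1\text{-connected}\ \Rightarrow\ \text{universally $\CH_0$-trivial}.
\]
The last property says that the diagonal has an integral Chow decomposition. It depends only on the integral Chow motive, and it holds if that motive is a sum of Tate motives.

For threefolds, the standard obstructions to the first three properties all pass through the last one. This is true of the torsion class of Artin and Mumford \cite{ArM}, of the specialization method of Voisin \cite{V} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}, and of its application to conic bundles by Hassett, Kresch and Tschinkel \cite{HKT}. These methods therefore say nothing about the following question.

\begin{question}\label{question main}
Let $X$ be a smooth projective rationally connected threefold over $\C$ whose integral Chow motive is a sum of Tate motives. Is $X$ necessarily $\A^1$-connected?
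\end{question}

In dimension at most two the answer is positive, since rationally connected curves and surfaces are rational. Fiammengo and L\"uders \cite{FL} recently found a universally $\CH_0$-trivial unirational fourfold that is not $\A^1$-connected. This answers questions of Hotchkiss--Stapleton and of Schreieder, and they report an independent example of Ottem. Their fourfold specializes in characteristic $2$ to a variety that is not separably rationally connected. We know of no published threefold separating the two properties.

There is a classical source of candidates. Let $S$ be a smooth projective rational surface, let $\Delta\subset S$ be a smooth connected curve of genus one, and let $\varepsilon\in H^1(\Delta,\Z/2)$ be nonzero. These data determine, up to birational equivalence, a standard conic bundle
\[
X(S,\Delta,\varepsilon)\to S
\]
with discriminant $\Delta$. It has $H^3=0$. Sarkisov \cite{Sar} proved that it is irrational whenever $|4K_S+\Delta|\neq\emptyset$; see also \cite{Pro}. His proof rests on birational rigidity, and so gives no information about stable or retract rationality.

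We take for $S$ a Halphen surface of index $m$. It carries a genus one fibration $t\colon S\to\P^1$ whose fiber over $0$ is $m$ times a smooth curve (see Section \ref{subsection Halphen}). We write $S_d=t^{-1}(d)$. Our main result answers Question \ref{question main} in the negative.

\begin{theorem}\label{main theorem}
Let $S$ be a complex Halphen surface of odd index $m\geq3$. For $d\in\C^\times$ with $S_d$ smooth and $0\neq\varepsilon\in H^1(S_d,\Z/2)$, put $X=X(S,S_d,\varepsilon)$.
\begin{enumerate}[label=$(\alph*)$]
\item For all $d$ and $\varepsilon$, the threefold $X$ is rationally connected and universally $\CH_0$-trivial, and its Chow motive with integral coefficients is
\[
\mathbf 1\oplus\LL^{\oplus 11}\oplus(\LL^2)^{\oplus 11}\oplus\LL^3 .
\]
If $m=3$, then $X$ is unirational.
\item For all but countably many $d$ and all $\varepsilon$, the threefold $X$ is not $\A^1$-connected. It is neither retract rational nor stably rational, and there is no dominant rational map $\P^3\dashrightarrow X$ of odd degree.
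\item If $(S,t)$ is defined over $\overline\Q$, then the conclusions of $(b)$ hold whenever $d$ is a sufficiently large prime number.
\end{enumerate}
\end{theorem}

The motive in $(a)$ is that of the rational threefold $S\times\P^1$. The obstruction behind $(b)$ also applies to conic bundles built from nodal plane curves, to which Sarkisov's theorem applies in degree at least $12$.

\begin{theorem}\label{theorem plane}
Let $E$ be a complex elliptic curve, let $0\neq\varepsilon\in H^1(E,\Z/2)$, and let $\mathcal L$ be a line bundle of degree at least $9$ on $E$. Map $E$ to $\P^2$ by a very general triple of sections of $\mathcal L$, and let $S$ be the blowup of $\P^2$ at the nodes of the image. Then the conclusions of Theorem \ref{main theorem}$(b)$ hold for $X(S,E,\varepsilon)$.
\end{theorem}

The paper is organized as follows. Section \ref{section preliminaries} recalls the facts we need about $R$-equivalence, conic bundles and Halphen surfaces. In Section \ref{section degeneration}, we let the discriminant degenerate to an odd multiple of an elliptic curve $F$. The special fiber then has a component that is fibered over $F$ in generalized Ch\^atelet surfaces. Rational curves in this component cannot move from one fiber to another, although zero-cycles can. So a Brauer class obstructs $R$-equivalence even if it exists only on the generic fiber, and only after an extension of the function field of $F$. In Section \ref{section motive}, we compute the motive in the Halphen case by comparing $S$ with its Jacobian. The two theorems are proved in Section \ref{section proofs}.

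\subsection*{Conventions and notation}
Varieties are integral. We write $(a,b)$ for the Brauer class of a quaternion algebra, and identify a smooth conic with its Brauer class. We use the following standard facts freely, always for $2$-torsion classes in characteristic $\neq2$; see \cite{CTSk}.
\begin{itemize}
\item On a regular integral scheme of dimension at most two, the Brauer group consists of the classes over the function field that have no residues.
\item For a field $M$, the classes on $\A^1_M$ and on $\P^1_M$ come from $\Br(M)$.
\item For a smooth conic $C$ over $M$, the kernel of $\Br(M)\to\Br(M(C))$ is generated by the class of $C$ (Witt).
\item The function field of a curve over an algebraically closed field has trivial Brauer group (Tsen).
\end{itemize}

\section{\texorpdfstring{$\A^1$}{A1}-connectedness and conic bundles}\label{section preliminaries}

\subsection{Preliminaries on \texorpdfstring{$R$}{R}-equivalence}

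Let $X$ be a proper scheme over a field $k$, and let $M$ be an extension of $k$. The relation of \emph{$R$-equivalence} on $X(M)$ is generated by $f(0)\sim f(1)$, for all $k$-morphisms $f\colon\P^1_M\to X$. We need two results about it.
\begin{enumerate}[label=(R\arabic*)]
\item In characteristic $0$, a birational morphism $X'\to X$ of smooth projective varieties induces a bijection $X'(M)/R\to X(M)/R$ for every $M$ \cite[Proposition 10]{CTS}.
\item For a proper scheme over a discrete valuation ring, $R$-equivalent rational points of the generic fiber specialize to $R$-equivalent points of the special fiber \cite{Kol}; see also \cite[Lemma 2.8]{FL}.
\end{enumerate}

\begin{definition}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $0$. We say that $X$ has \emph{odd $R$-index} if there is a finite extension $M/k(X)$ of odd degree such that the generic point of $X$ is $R$-equivalent in $X(M)$ to a point of $X(k)$.
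\end{definition}

This means that the index of $R$-triviality of \cite[Definition 2.10]{FL} is odd. By (R1), the property is a birational invariant. It is preserved by extensions of algebraically closed base fields. The following lemma is essentially contained in \cite[Section 2.2]{FL}.

\begin{lemma}\label{lemma odd index}
If $X$ is $\A^1$-connected, or retract rational, or admits a dominant rational map $\P^{\dim X}\dashrightarrow X$ of odd degree, then $X$ has odd $R$-index.
\end{lemma}

\begin{proof}
A retract rational $X$ is $\A^1$-connected, and an $\A^1$-connected $X$ has a single $R$-equivalence class over $k(X)$; see \cite[Sections 2.3 and 2.4]{AM}. In the last case, take $M=k(\P^{\dim X})$ and join the generic point of projective space to a general $k$-point by a line.
\end{proof}

\subsection{Conic bundles with elliptic discriminant}

Let $(S,\Delta,\varepsilon)$ be as in the introduction. By the Artin--Mumford sequence \cite[Theorem 1]{ArM}, there is a class $\alpha\in\Br(\C(S))[2]$ with residue $\varepsilon$ along $\Delta$ and no residue along any other curve of $S$. It is unique because $\Br(S)=0$.

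The class $\alpha$ is that of a conic, and this conic is the generic fiber of a \emph{standard conic bundle} $p\colon X\to S$; see \cite{ArM,Sar} or \cite[Section 3]{Pro}. This means that $X$ is a smooth projective threefold, the fibers over $S\setminus\Delta$ are smooth conics, and the fibers over $\Delta$ are pairs of distinct lines, permuted according to $\varepsilon$. We denote any such $X$ by $X(S,\Delta,\varepsilon)$.

\begin{lemma}\label{lemma b3}
The threefold $X$ is rationally connected, $b_2(X)=b_2(S)+1$, and $b_3(X)=0$.
\end{lemma}

\begin{proof}
Two general points of $S$ lie on a rational curve, over which $p$ has a section by Tsen's theorem. So $X$ is rationally connected. Hence $b_1(X)=0$, and $b_2(X)$ is the Picard number of $X$. Since $\varepsilon\neq0$, the preimage of each irreducible curve of $S$ is irreducible, so that $b_2(X)=b_2(S)+1$. The Euler characteristic of $X$ is
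\[
2\chi(S\setminus\Delta)+3\chi(\Delta)=2\chi(S)=2+2b_2(X),
\]
which forces $b_3(X)=0$.
\end{proof}

\subsection{Halphen surfaces}\label{subsection Halphen}

Choose nine distinct points $p_1,\dots,p_9$ on a smooth cubic $F\subset\P^2$ such that $\sO_F(3)(-\sum p_i)$ has order exactly $m$ in $\Pic(F)$. By a \emph{Halphen surface of index $m$} we mean the blowup $S$ of $\P^2$ at these points. Such surfaces exist over $\overline\Q$ for every $m$.

We denote the strict transform of the cubic again by $F$. Then $b_2(S)=10$, $K_S\sim-F$, and the normal bundle of $F$ has order $m$. The pencil $|mF|$ defines a genus one fibration $t\colon S\to\P^1$, which we normalize so that $t^*(0)=mF$. Each exceptional curve has degree $m$ over $\P^1$. The relatively minimal Jacobian fibration $J\to\P^1$ is a rational elliptic surface, and its fibers are anticanonical. For these facts, see \cite[Chapter V, \S6]{CD}.

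\section{Rational curves on a degeneration}\label{section degeneration}

\subsection{A general result}

\begin{notation}\label{notation dvr}
Throughout this section, $\Lambda$ is a complete discrete valuation ring with uniformizer $\pi$. Its fraction field $K$ has characteristic $0$, and its residue field $k$ is algebraically closed of characteristic $\neq2$. We let $F$ be a smooth projective connected curve of positive genus over $k$, and put $\kappa=k(F)$.
\end{notation}

Let $c\in\kappa^\times$ be a nonsquare. Let $P\in\kappa[x]$ be a separable polynomial of degree at least $3$ whose splitting field $\kappa'$ has odd degree over $\kappa$. We call such a pair $(c,P)$ \emph{admissible}.

Let $Y\to\P^1_\kappa$ be the usual smooth projective model of the surface $y^2-cz^2=P(x)$. Its generic fiber is the conic $(c,P)$, and each geometric fiber is a smooth conic or a pair of distinct lines. Put $L=\kappa(Y)$ and let $\delta\in Y(L)$ be the generic point.

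\begin{lemma}\label{lemma Chatelet}
Let $L'/L$ be a finite extension of odd degree. Every point of $Y(L')$ that is $R$-equivalent to $\delta$ lies over the generic point of $\P^1_\kappa$.
\end{lemma}

\begin{proof}
Note that $c$ is not a square in $\kappa'$. Choose three roots $\theta_1,\theta_2,\theta_3\in\kappa'$ of $P$, and put
\[
\beta=\Bigl(c,\ \frac{x-\theta_1}{x-\theta_2}\Bigr)\in\Br(\kappa'(x)).
\]
Its only residues are at $\theta_1$ and $\theta_2$, and both equal $c$. The fibers of $Y_{\kappa'}$ over these points are integral, and their function fields contain $\sqrt c$. Hence $\beta$ defines a class in $\Br(Y_{\kappa'})$.

The residue at $\theta_1$ shows that $\beta\neq0$ in $\Br(\kappa'(x))$, and the residue at $\theta_3$ shows that $\beta\neq(c,P)$. By Witt's theorem, $\beta$ is nonzero over $\kappa'(Y)$.

On the other hand, $\beta$ vanishes at every scheme-theoretic point of a closed fiber of $Y_{\kappa'}\to\P^1_{\kappa'}$. At closed points this is Tsen's theorem. The same theorem shows that the normalization of a component of a closed fiber is a projective line over a finite extension of $\kappa'$, and that the Brauer group of this line is zero. This takes care of the generic points of the components.

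Let $L''$ be a compositum of $L'$ and $\kappa'$ over $\kappa$. Since $\kappa'/\kappa$ is Galois of odd degree, $L''$ has odd degree over $L$, and hence over $\kappa'(Y)$. Thus $\beta(\delta)\neq0$ in $\Br(L'')$. The value of $\beta$ is constant on $R$-equivalence classes, so no point that is $R$-equivalent to $\delta$ can lie in a closed fiber.
\end{proof}

The next theorem specializes $R$-equivalence rather than zero-cycles, as in \cite[Proposition 2.20]{FL}. We avoid resolving the special fiber by using a class that vanishes on vertical subvarieties, an idea due to Schreieder \cite{Sch}. Here the class need not be unramified over $k$. What replaces this condition is the fact that homotopies preserve the fibers of a map to a curve of positive genus, which is used systematically in \cite{BS}.

\begin{theorem}\label{theorem specialization}
Let $B$ be a smooth affine $\Lambda$-scheme with geometrically integral fibers such that $k(B_k)=\kappa(x)$. Let $a,b\in\sO(B)^\times$, and let $Q\subset B\times\P^2$ be given by $aT_0^2+bT_1^2=T_2^2$. Suppose that the generic fiber of $Q_k\to B_k$ is the conic $(c,P)$ for an admissible pair. Then no smooth projective model of $Q_{\overline K}$ has odd $R$-index.
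\end{theorem}

\begin{proof}
Embed $B$ as a dense open subscheme of an integral projective $\Lambda$-scheme $\overline B$. Let $\overline Q$ be the closure of $Q$ in $\overline B\times\P^2$. The preimage of $B$ in $\overline Q$ is $Q$. If $\eta=\Spec\kappa(x)$ denotes the generic point of $B_k$, then the fiber $\overline Q_\eta$ is identified with the generic fiber of $Y\to\P^1_\kappa$.

Suppose that the conclusion fails. Then a projective resolution of $\overline Q_{\overline K}$ has odd $R$-index. We may replace $K$ by a finite extension, as this does not change the special fiber. So we may assume that there is an extension $M/K(Q)$ of odd degree such that the generic point is $R$-equivalent in $\overline Q(M)$ to a $K$-point.

The local ring of $Q$ at the generic point of $Q_k$ is a discrete valuation ring with fraction field $K(Q)$ and residue field $L$. As $M/K(Q)$ is separable, its degree is the sum $\sum e_if_i$ over the extensions of this valuation to $M$. One of these extensions therefore has a residue field $L'$ of odd degree over $L$. By (R2), there are points $y_0,\dots,y_r\in\overline Q_k(L')$ and $k$-morphisms
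\[
f_i\colon\P^1_{L'}\to\overline Q_k,\qquad f_i(0)=y_{i-1},\quad f_i(1)=y_i,
\]
such that $y_0=\delta$ and $y_r$ comes from $\overline Q_k(k)$. Let $\iota\colon\kappa\to L'$ be the inclusion $\kappa\subset L\subset L'$.

\medskip
\noindent\textbf{Claim.} Each $y_i$ lies in $\overline Q_\eta$, induces the embedding $\iota$ on $\kappa$, and is $R$-equivalent to $\delta$ in $Y(L')$.
\medskip

This is clear for $y_0$. Assume it for $y_{i-1}$. Since $B_k$ is reduced and open in $\overline B_k$, the local ring of $\overline B_k$ at $\eta$ is the field $\kappa(x)$. Hence $f_i$ restricts to a morphism
\[
\Spec\sO_{\P^1_{L'},0}\to\overline Q_\eta\to Y.
\]
Its composite with $Y\to\Spec\kappa\to F$ extends to a morphism $\P^1_{L'}\to F$. This factors through $\Spec L'$, because $F$ has positive genus. So the homomorphism $\kappa\to\sO_{\P^1_{L'},0}$ takes values in $L'$, and evaluation at $0$ shows that it equals $\iota$.

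The displayed map is thus a $\kappa$-morphism. As $Y$ is proper over $\kappa$, it extends to a $\kappa$-morphism $g\colon\P^1_{L'}\to Y$. The point $g(1)$ is $R$-equivalent to $\delta$, so it lies in $\overline Q_\eta$ by Lemma \ref{lemma Chatelet}. Therefore $g$ maps $\Spec\sO_{\P^1_{L'},1}$ into $\overline Q_\eta$. It agrees there with $f_i$, since the two agree at the generic point and $\overline Q_k$ is separated. We conclude that $y_i=g(1)$, which proves the claim.

The claim for $i=r$ is absurd, since a $k$-point cannot lie over $\eta$.
\end{proof}

\subsection{Application to conic bundles with elliptic discriminant}

We now show that an admissible pair appears when the discriminant degenerates to an odd multiple of $F$, provided that its sheets can be separated by a single rescaling.

\begin{proposition}\label{proposition discriminant}
Let $S$ and $\sE$ be smooth projective $\Lambda$-schemes whose geometric fibers are connected surfaces and connected curves of genus one, respectively. Let $\varphi\colon\sE\dashrightarrow S$ be a rational map over $\Lambda$ that maps $\sE_K$ birationally onto a curve $\Delta\subset S_K$. Let $\xi$ be the generic point of $\sE_k$. Assume the following.
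\begin{enumerate}[label=$(\arabic*)$]
\item The restriction of $\varphi$ to $\sE_k$ is an \'etale Galois cover, of odd degree $m\geq3$, of a smooth curve $F\subset S_k$.
\item Let $A$ be the local ring of $S$ at the generic point of $F$. There are $z\in A$ and $0\neq s\in\pi\Lambda$ such that $(\pi,z)$ is the maximal ideal of $A$, the function $\varphi^*(z/s)$ lies in $\sO_{\sE,\xi}$, and its residue $h$ generates $k(\sE_k)$ over $\kappa=k(F)$.
\end{enumerate}
Let $\alpha\in\Br(\overline K(S))$ be the class of a conic. Suppose that its residue along $\Delta$ is a nonzero class $\varepsilon\in H^1(\sE_{\overline K},\Z/2)$, and that it has no other residue on $S_{\overline K}$. Then no smooth projective threefold with the function field of this conic has odd $R$-index.
\end{proposition}

\begin{proof}
By (1), the curve $F$ has genus one. The hypotheses are preserved by finite extensions of $K$. Put
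\[
A'=A[z/s]=A[x]/(sx-z).
\]
This ring is flat over $\Lambda$, and it satisfies $A'[1/\pi]=A[1/\pi]$ and $A'/\pi=\kappa[x]$. So $A'_{(\pi)}$ is a discrete valuation ring of $K(S)$ with uniformizer $\pi$ and residue field $\kappa(x)$.

By smooth and proper base change, $\varepsilon$ comes from a class in $H^1(\sE,\Z/2)$, whose restriction $\varepsilon_k$ to $\sE_k$ is nonzero. After a finite extension of $K$, we have $\alpha=(a,b)$ with $a,b\in K(S)^\times$, and the only residue of $(a,b)$ on $S_K$ is this class along $\Delta$. After a further quadratic extension, $a$ and $b$ have even valuation in $A'_{(\pi)}$. We may thus assume that they are units there. Let $\overline\alpha=(\overline a,\overline b)\in\Br(\kappa(x))$.

The ring $A'_{(\pi)}$ is the local ring, at the generic point of the special fiber, of a smooth affine $\Lambda$-scheme $B$ with geometrically integral fibers on which $a$ and $b$ are units. Indeed, take a suitable open subscheme of $\{sx=z\}\subset U\times\A^1$, where $U\subset S$ is a small neighborhood of the generic point of $F$. By Theorem \ref{theorem specialization}, it suffices to show that $\overline\alpha=(c,P)$ for an admissible pair.

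\medskip
\noindent\textbf{Step 1:} \emph{The homomorphism $\varphi^*\colon A'\to\sO_{\sE,\xi}$ is surjective.}

The ring $\varphi^*(A)$ is an excellent local domain of dimension one, with fraction field $K(\sE)$ and residue field $\kappa$. Its normalization is finite over it. The local rings of the normalization are discrete valuation rings dominating $\Lambda$, with residue fields finite over $\kappa$.

Each of these valuations has a center on $\sE_k$. If the center were a closed point, the valuation would be given by an exceptional curve of a sequence of point blowups of the regular surface $\sE$. Its residue field would then be rational over $k$, and could not contain $\kappa$ by L\"uroth's theorem. Hence the normalization is $\sO_{\sE,\xi}$, which is therefore a finite $A$-module. By (2), the map $A'\to\sO_{\sE,\xi}$ is surjective modulo $\pi$. It is then surjective by Nakayama's lemma.

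\medskip
\noindent\textbf{Step 2:} \emph{Computation of $\overline\alpha$.}

Let $P\in\kappa[x]$ be the minimal polynomial of $h$. It is separable of degree $m$, with splitting field $k(\sE_k)$. By Step 1, the closure of $\Delta$ in $\Spec A'$ meets the special fiber $\A^1_\kappa$ exactly in the reduced point $q_0$ defined by $P$.

Let $q$ be a closed point of $\A^1_\kappa$. The ring $A'_q$ is regular of dimension two, and $\alpha$ has no residue along $\pi=0$. If $q\neq q_0$, then $\alpha\in\Br(A'_q)$, so $\overline\alpha$ has no residue at $q$.

At $q_0$, the closure of $\Delta$ is defined by an element $f$ such that $(\pi,f)$ is the maximal ideal. Represent $\varepsilon$ by a unit of $\sO_{\sE,\xi}$, and lift it to a unit $e\in A'_{q_0}$. Then $\alpha-(e,f)$ lies in $\Br(A'_{q_0})$. So the residue of $\overline\alpha$ at $q_0$ is the class of $\overline e$, which is $\varepsilon_k$.

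As $m$ is odd, the map $H^1(F,\Z/2)\to H^1(\sE_k,\Z/2)$ is injective. Both groups have order four, so it is bijective. Thus $\varepsilon_k$ is represented by a nonsquare $c\in\kappa^\times$, and the pair $(c,P)$ is admissible. The class $\overline\alpha-(c,P)$ has no residue on $\A^1_\kappa$. It therefore comes from $\Br(\kappa)=0$.
\end{proof}

\section{The motive in the Halphen case}\label{section motive}

In this section, $S$ is a complex Halphen surface of odd index $m$, the curve $\Delta=S_d$ is a smooth fiber, and $p\colon X=X(S,\Delta,\varepsilon)\to S$ is a standard conic bundle with Brauer class $\alpha$. Fix $x_0\in X(\C)$. By Lemma \ref{lemma b3}, every point of $X(\C)$ is rationally equivalent to $x_0$.

\subsection{Zero-cycles}

Bloch, Kas and Lieberman \cite{BKL} studied zero-cycles on a genus one fibration by passing to its Jacobian. We lift this comparison to the conic bundle.

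Let $U\subset\P^1$ be the open set over which $t$ is smooth, and let $\Gamma\subset S$ be an exceptional curve. Then $S_U$ is a torsor under $J_U$. The formula $\mu(y)=\sO(my-\Gamma)$, read on each fiber, defines a finite \'etale $U$-morphism $\mu\colon S_U\to J_U$ of degree $m^2$ with $\mu(y+e)=\mu(y)+me$. As $m$ is odd, there is a unique $\varepsilon_0\in H^1(J_d,\Z/2)$ with $\mu^*\varepsilon_0=\varepsilon$. Put $X_0=X(J,J_d,\varepsilon_0)$.

\begin{lemma}\label{lemma Jacobian}
The generic fiber of $X\to S$ is the pullback under $\mu$ of the generic fiber of $X_0\to J$. The threefold $X_0$ is rational. If $m=3$, then $X$ is unirational.
\end{lemma}

\begin{proof}
Let $\alpha_0\in\Br(J\setminus J_d)$ be the class of $X_0$. The residue of $\mu^*\alpha_0$ along $\Delta$ is $\varepsilon$. The rational map $\mu\colon S\dashrightarrow J$ is defined at the generic point of any other curve of $S$, and sends that point into $J\setminus J_d$. So $\mu^*\alpha_0$ has no other residue, and $\mu^*\alpha_0=\alpha$.

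The surface $J$ has a morphism to $\P^1$ whose generic fiber $\ell$ is a projective line over $\C(\lambda)$. We have $J_d\cdot\ell=-K_J\cdot\ell=2$. Over $\ell$, the threefold $X_0$ restricts to a conic bundle surface with two singular geometric fibers, so its canonical class has square $6$. It has a $\C(\lambda)$-point by Tsen's theorem. A smooth projective geometrically rational surface with a rational point and $K^2\geq5$ is rational \cite{Isk}. Hence $X_0$ is rational.

The same construction on $S$ gives a conic bundle surface with a rational point and $2m$ singular fibers. A conic bundle over $\P^1$ with a rational point and at most seven singular fibers is unirational \cite{KM}. This applies when $m=3$.
\end{proof}

\begin{lemma}\label{lemma fibers}
Let $V$ be a nonempty open subset of an affine space over $\C$. Let $T\to V$ be finite \'etale of degree $r$, and let $T\to X$ be a morphism. For every extension $M/\C$ and every $v\in V(M)$, the image of the fiber $T_v$ in $\CH_0(X_M)$ is $r[x_0]$.
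\end{lemma}

\begin{proof}
Join $v$ to a point $v_0\in V(\C)$ by a line. The part of $T_M$ over this line extends to a finite flat cover of $\P^1_M$ by a smooth projective curve, which maps to $X_M$. So $T_v$ and $T_{v_0}$ have the same class in $\CH_0(X_M)$. The latter is a sum of $r$ complex points.
\end{proof}

\begin{proposition}\label{proposition CH0}
Let $M=\C(X)$, and let $\delta\in X(M)$ be the generic point. Then $[\delta]=[x_0]$ in $\CH_0(X_M)$. Equivalently, $X$ is universally $\CH_0$-trivial.
\end{proposition}

\begin{proof}
Put $y=p(\delta)\in S(M)$. Choose an \'etale divisor of degree two on the generic fiber of $p$, and spread it out over an open subset of the rational surface $S$. Its fiber over $y$ is a divisor of degree two on the conic $X_y\simeq\P^1_M$, and hence is equivalent to $2\delta$. Lemma \ref{lemma fibers} gives
\begin{equation}\label{equation two}
2[\delta]=2[x_0].
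\end{equation}

Let $C\subset S_M$ and $G\subset J_M$ be the fibers over $t(y)\in\P^1(M)$. Then $G$ is an elliptic curve over $M$, and $e\mapsto y+e$ identifies it with $C$. Over $C$, the map $p$ is a smooth conic bundle. Its class vanishes at $y$, because $\delta$ lies over $y$.

By the Hochschild--Serre spectral sequence, the classes in $\Br(G)$ that vanish at the origin form the group $H^1(M,\Pic^0 G_{\overline M})$. The map $[2]^*$ acts on this group as multiplication by $2$. Since $2\alpha=0$, the conic bundle acquires a section after pullback along $e\mapsto y+2e$. We obtain a morphism
\[
g\colon G\to X_M\quad\text{with}\quad p(g(e))=y+2e .
\]
Two rational points of a smooth conic are rationally equivalent, so $[g(0)]=[\delta]$. The divisor $G[m]$ is linearly equivalent to $m^2$ times the origin. Therefore $m^2[\delta]=g_*[G[m]]$.

As $m$ is odd, $e\mapsto y+2e$ maps $G[m]$ isomorphically onto $Z=\mu^{-1}(\mu(y))$. Thus $g(G[m])$ is a section of $p$ over the finite \'etale $M$-scheme $Z$.

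By Lemma \ref{lemma Jacobian}, $\mu$ is covered by a rational map $f\colon X\dashrightarrow X_0$ of degree $m^2$, which is the base change of $\mu$ over the generic point of $J$. So $f^{-1}(f(\delta))$ is a second section of $p$ over $Z$. The two sections are rationally equivalent, one point of $Z$ at a time. Since $X_0$ is rational, Lemma \ref{lemma fibers} applies to $f$ and gives
\[
m^2[\delta]=[f^{-1}(f(\delta))]=m^2[x_0].
\]
Together with \eqref{equation two}, this proves the proposition.
\end{proof}

\subsection{From z-cycles to the motive}

We pass to the whole motive by combining the decomposition of the diagonal with its transpose; compare \cite{Shen}. All motives have integral coefficients.

\begin{lemma}\label{lemma Tate}
Let $W$ be a universally $\CH_0$-trivial smooth projective complex threefold with $b_3(W)=0$. Then the Chow motive of $W$ is a sum of Tate motives.
\end{lemma}

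\begin{proof}
Fix $w\in W(\C)$. The correspondence $e=\mathrm{id}_W-[W\times w]-[w\times W]$ is an idempotent equal to its transpose. It suffices to treat the summand $N=(W,e)$.

By assumption, $e$ is supported on $D\times W$ for a divisor $D$. Resolve the images in $D$ of the components of this cycle. We get $e=\sum_i Z_i\circ j_i^t$, where $j_i\colon D_i\to W$ is a morphism from a smooth projective variety of dimension at most two, and $Z_i\in\CH_3(D_i\times W)$. Hence
\[
e=e\circ e^t=\sum_{i,l}Z_i\circ(j_i^t\circ j_l)\circ Z_l^t .
\]
The class $j_i^t\circ j_l$ on $D_l\times D_i$ has dimension $\dim D_i+\dim D_l-3\leq1$. It is a combination of images of points or of smooth projective curves. So $e$ factors through a sum of Tate motives and of motives $h(C)\otimes\LL$, with $C$ a smooth projective curve.

Using the decompositions $h(C)=\mathbf 1\oplus h^1(C)\oplus\LL$, we can write $\mathrm{id}_N=u+ba$. Here $u$ factors through a sum of Tate motives, while
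\[
a\colon N\to H,\qquad b\colon H\to N,\qquad H=\bigoplus_C h^1(C)\otimes\LL .
\]
Endomorphisms of $H$ are endomorphisms of a product of Jacobians, so they are detected by the rational cohomology of $H$. This cohomology is concentrated in degree three, and $b_3(W)=0$. Hence $ab=0$.

It follows that $(ba)^2=0$, so $u$ is invertible. Thus $N$ is a summand of a sum of Tate motives. As $\mathrm{Hom}(\LL^i,\LL^j)$ is $\Z$ for $i=j$ and zero otherwise, $N$ is itself such a sum.
\end{proof}

\section{Proofs of the main theorems}\label{section proofs}

We pass between $\C$ and $\overline K$ as follows. Suppose that a complex variety has odd $R$-index. The variety, the extension of odd degree and the chain of rational curves are all defined over a countable algebraically closed field $k_1\subset\C$. We may take $k_1$ to contain any given countable subfield. Since $\overline K$ is uncountable, any embedding of that subfield in $\overline K$ extends to $k_1$, and the resulting variety over $\overline K$ has odd $R$-index.

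By Lemma \ref{lemma odd index}, the negative assertions therefore follow once we embed a countable field of definition of the surface, the discriminant and its double cover in some $\overline K$, in such a way that Proposition \ref{proposition discriminant} applies.

\medskip
\noindent\textbf{Proof of Theorem \ref{main theorem}.}
Part $(a)$ follows from Lemmas \ref{lemma b3} and \ref{lemma Jacobian}, Proposition \ref{proposition CH0} and Lemma \ref{lemma Tate}. The multiplicities are the Betti numbers of $X$.

For $(b)$ and $(c)$, let $k_0\subset\C$ be a countable algebraically closed field of definition of $(S,t)$. Let $\widetilde S$ be the normalization of $S\setminus S_\infty$ in the extension $w^m=t$. Near $F$ we can locally write $t=uz^m$, where $z$ is an equation of $F$ and $u$ is a unit. So $\widetilde S\to S\setminus S_\infty$ is a $\mu_m$-torsor, obtained locally by adjoining $u^{1/m}=w/z$.

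The fiber $\widetilde F$ of the projective morphism $w\colon\widetilde S\to\A^1$ over $0$ is the cyclic \'etale cover of $F$ defined by the normal bundle. It is connected, since that bundle has order exactly $m$. In particular, $w$ is smooth over a neighborhood of $0$. Fix an equation $z$ at the generic point of $F$. Then $z/w$ is a unit at the generic point of $\widetilde F$, and its residue generates $k_0(\widetilde F)$ over $k_0(F)$.

To prove $(b)$, suppose that $d$ is transcendental over $k_0$. Take $\Lambda=k_0[[s]]$, and extend $d\mapsto s^m$ to a $k_0$-embedding of $\overline{k_0(d)}$ in $\overline K$. Let $\sE$ be the fiber of $\widetilde S$ over the $\Lambda$-point $w=s$, and let $\varphi\colon\sE\to S_\Lambda$ be the natural map. It identifies $\sE_K$ with the fiber $t=s^m$, and it restricts to $\widetilde F\to F$ on special fibers. Moreover, $\varphi^*(z/s)$ is the restriction of $z/w$. So Proposition \ref{proposition discriminant} applies, whatever the choice of $\varepsilon$.

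To prove $(c)$, take $k_0=\overline\Q$. For some multiple $n$ of $2m$, the objects $S$, $F$, $\widetilde S$, $w$ and $z$ spread out over the ring of integers of a number field with $n$ inverted, with the properties above holding in every geometric fiber. Let $d$ be a prime not dividing $n$. Let $\Lambda$ be the completed strict henselization, at a prime above $d$, of the ring of integers of a number field containing $s=d^{1/m}$ and the field of definition. Then $0\neq s\in\pi\Lambda$. The fiber $\sE$ over $w=s$ is smooth over $\Lambda$, and it again satisfies the hypotheses of Proposition \ref{proposition discriminant}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{theorem plane}.}
Let $k_0\subset\C$ be a countable algebraically closed field of definition of $(E,\varepsilon,\mathcal L)$. Choose an isogeny $\rho\colon E\to F$ of degree three over $k_0$. There is a line bundle $\mathcal N$ of degree three on $F$ such that $\mathcal L\otimes\rho^*\mathcal N^{-1}$ has a nonzero section $\sigma$. Indeed, any $\mathcal N$ will do if $\deg\mathcal L>9$, and the map $\rho^*\colon\Pic^3(F)\to\Pic^9(E)$ is surjective.

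Embed $F$ in $\P^2$ by a basis $T_0,T_1,T_2$ of $H^0(F,\mathcal N)$, and let $G$ be its cubic equation. Put
\[
\psi=(\sigma\rho^*T_0,\ \sigma\rho^*T_1,\ \sigma\rho^*T_2)\in H^0(E,\mathcal L)^3 .
\]
Then $G(\psi)=0$.

Let $\phi\in H^0(E_\C,\mathcal L)^3$ be a triple whose coordinates in a $k_0$-basis are algebraically independent over $k_0$. Take $\Lambda=\C[[s]]$. The coordinates of $\varphi=\psi+s\phi$ are also algebraically independent over $k_0$. So $\phi\mapsto\varphi$ defines a $k_0$-embedding of the field of definition of $\phi$ in $K$.

We apply Proposition \ref{proposition discriminant} to $\varphi\colon E_\Lambda\dashrightarrow\P^2_\Lambda$. This map is birational onto its image on generic fibers, and it restricts to $\rho$ on special fibers. On $\P^2$, the class $\alpha$ has a residue only along the image of $E$. It remains to check condition (2). For $z=G/T_0^3$, the function $\varphi^*(z/s)$ is regular at the generic point of the special fiber, with residue
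\[
h(\phi)=\psi_0^{-3}\sum_{i=0}^2\frac{\partial G}{\partial T_i}(\psi)\,\phi_i\ \in\ \C(E).
\]
The triples with $h(\phi)\in\C(F)$ form a linear subspace defined over $k_0$. This subspace is proper: we have $h(\tau,0,0)/h(\tau',0,0)=\tau/\tau'$, and these ratios generate $\C(E)$ because $\mathcal L$ is very ample. So $h(\phi)\notin\C(F)$ for our triple. As $[\C(E):\C(F)]=3$, the element $h(\phi)$ generates $\C(E)$ over $\C(F)$. \qed

\begin{remark}
Both proofs need a valuation at which the discriminant degenerates. We do not know whether \emph{every} threefold in Theorem \ref{main theorem} fails to be $\A^1$-connected. For $m\geq5$ they are all irrational by Sarkisov's theorem, since $4K_S+S_d\sim(m-4)F$. We also do not know whether the threefolds of Theorem \ref{theorem plane} are universally $\CH_0$-trivial. If they are, then their motives are sums of Tate motives by Lemmas \ref{lemma b3} and \ref{lemma Tate}.
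\end{remark}

\end{document}
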